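\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A linear light cone in equilibrium]{A linear light cone for the Bose-Hubbard model in equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

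\begin{document}

\begin{abstract}
We prove that quantum information propagates with finite speed in the Gibbs states and ground states of the Bose-Hubbard model, in every dimension and for all values of the temperature, the chemical potential and the repulsion. The bound is uniform in the volume and requires equilibrium only in the region that the signal has to cross. In dimensions $d\ge2$, earlier bounds for these states allowed the speed to diverge with time. The proof is a multiscale analysis that combines the finite speed of particle transport with the stability of equilibrium under conditioning on distant events. No decay of correlations is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A disturbance of a medium at rest should spread at a speed that depends on the medium and not on the time elapsed. For quantum spin systems this is the theorem of Lieb and Robinson \cite{LR}: up to small errors, a local observable evolved for a time $t$ acts only within distance $v|t|$ of its initial support. The velocity $v$ of this \emph{linear light cone} is proportional to the norm of the local interactions. The theorem therefore does not apply to bosons, and there are bosonic lattice models in which signals do accelerate \cite{EG}.

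In the Bose-Hubbard model the particles move with bounded speed \cite{SHOE,FLS,FLS2,KVS}. Information can be faster than the particles, because the hopping term on a bond carrying $n$ bosons has size $n$. Faupin, Lemm and Sigal \cite{FLS} proved a linear light cone for signals that cross an initially empty, or almost empty, region. One would like to know whether the speed remains finite when this region is filled with the gas itself, in thermal equilibrium or in its ground state. Kuwahara and Saito \cite{KS} obtained a cone of radius $t\log^2t$ and asked for a strictly linear one. Yin and Lucas \cite{YL} obtained a linear cone in all dimensions at infinite temperature, and pointed out that their bound does not cover the state $e^{-\beta H}$.

In this paper we prove that the light cone is linear at every finite temperature and in the ground state, in all dimensions. There is no small parameter, and we assume neither a spectral gap nor clustering. The result thus applies equally to normal, Mott insulating and superfluid phases and to the transitions between them.

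\subsection{Model and first main result}

Let $\Lambda$ be any finite subset of $\mathbb Z^d$. On the bosonic Fock space over $\ell^2(\Lambda)$ we consider
\begin{equation}\label{H}
H=H_\Lambda:=-\sum_{\substack{x,y\in\Lambda\\|x-y|=1}}J_{xy}b_x^*b_y+\frac g2\sum_{x\in\Lambda}n_x(n_x-1)-\mu\sum_{x\in\Lambda}n_x ,
\end{equation}
where $n_x=b_x^*b_x$, $J_{yx}=\overline{J_{xy}}$, $|J_{xy}|\le J$, $g>0$ and $\mu\in\R$. We put $N_X:=\sum_{x\in X}n_x$, $N:=N_\Lambda$ and
\[
A_t:=e^{itH}Ae^{-itH},\qquad \cB(z,r):=\{x\in\Lambda\,|\,|x-z|<r\}\quad(z\in\R^d).
\]
Distances are Euclidean. The algebra of bounded operators acting only on the sites of $X$ is denoted by $\cA_X$, and its elements are said to be \emph{localized} in $X$. We write $|A|^2=A^*A$.

For $0<\beta<\infty$, the \emph{equilibrium state} at inverse temperature $\beta$ is $\omega(A)=\mathrm{Tr}(e^{-\beta H}A)/\mathrm{Tr}(e^{-\beta H})$. For $\beta=\infty$, an equilibrium state is any state supported in the lowest eigenspace of $H$.

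\begin{theorem}[Lieb-Robinson bound in equilibrium]\label{thm:LR}
Let $d\ge1$, $J,g>0$, $\mu\in\R$ and $0<\beta\le\infty$. There are $a>0$, depending only on $d$, and $v,C<\infty$, depending only on $d,J,g,\mu,\beta$, with the following property. Let $\omega$ be an equilibrium state at inverse temperature $\beta$ and let $r\ge1$. Suppose that $A$ and $B$ commute with $N$ and are localized in $\cB(0,r)$ and in $Y\subset\cB(0,2r)^c$, respectively. Then, for all $|t|\le r/v$,
\begin{equation}\label{eq:LR}
\omega\big(|[A_t,B]|^2\big)\le C|Y|e^{-r^a}\|A\|^2\|B\|^2 .
\end{equation}
\end{theorem}

Theorem \ref{thm:LR} is proven in Section \ref{sec:main}.

\subsection{Discussion and interpretation}

The left side of \eqref{eq:LR} is an out-of-time-order correlator. It bounds the square of the response function $\omega([A_t,B])$. For observables of fixed support, both quantities therefore decay faster than any power of the distance outside a cone whose slope is independent of time and volume.

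We compare this with the literature; see \cite{LemmRub} for a review. The $t\log^2t$ cone of \cite{KS} holds in stationary states with an exponential moment of $n_x$. The linear cone of \cite{YL} holds in the product states proportional to $e^{-cN}$ and, for $d=1$, in all states of finite density. For general states of bounded density, Kuwahara, Vu and Saito \cite{KVS} proved a cone of radius $t^d$, up to logarithms, and showed that time-dependent Hamiltonians can attain it. Elgart and Lemm \cite{EL} gave a shorter proof of this bound. Kuwahara and Lemm \cite{KL} improved the exponent for translation-invariant systems with repulsion $n_x^p$ and large $p$. The linear bound of \cite{Eisert} for perturbations of stationary states concerns particle numbers. To our knowledge, Theorem \ref{thm:LR} is the first linear light cone for general local observables in the finite-temperature states and the positive-density ground states of \eqref{H} with $d\ge2$.

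The logarithms in \cite{KS} reflect a real obstacle. A region of size $t$ contains rare, highly occupied sites, so any truncation of the occupation numbers must grow with $t$. Stationarity controls the density at each single time. It does not exclude that a signal meets a dense spot at every step of its journey, and to exclude this one needs a decoupling of rare events at different times. The same obstacle lies behind the $t\log^\alpha t$ bounds for classical anharmonic crystals in equilibrium \cite{MPPT,BCDM}.

\begin{remark}\normalfont
\begin{enumerate}[label=(\roman*)]
\item Our constants are far from optimal. We do not obtain exponential decay outside the cone, and we do not show that $v$ stays bounded as $\beta\to\infty$.
\item The theorem does not cover global quenches, such as the evolution of a product state with one boson per site in $d\ge2$.
\end{enumerate}
\end{remark}

\subsection{Generalization: propagation through a region in equilibrium}

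Theorem \ref{thm:LR} follows from a local approximation of the dynamics, for which equilibrium is needed only in an annulus. Let
\[
[A_t]_r:=e^{itH_{\cB(0,2r)}}Ae^{-itH_{\cB(0,2r)}},\qquad
\cN_r:=\sum_{x\in\Lambda}e^{-(|x|-2r)_+/r}\,n_x .
\]
We say that $A$ changes $N$ by at most $r$ if $\one(N=m)A\one(N=n)=0$ for $|m-n|>r$.

\begin{theorem}[Local approximation]\label{thm:loc}
There are constants $a,v,C$, with the same dependence on the parameters as in Theorem \ref{thm:LR}, such that the following holds. Let $\omega$ be an equilibrium state, let $r\ge1$, and let $\gamma$ be a positive normal functional with
\begin{equation}\label{eq:hyp}
\gamma(T)\le K\omega(T)\quad\text{for all } T\ge0 \text{ localized in }\cB(0,2r)\setminus\cB(0,r).
\end{equation}
If $A$ is localized in $\cB(0,r)$ and changes $N$ by at most $r$, then, for all $|t|\le r/v$,
\begin{equation}\label{eq:loc}
\gamma\big(|A_t-[A_t]_r|^2\big)\le Ce^{-r^a}\|A\|^2\big(K+\gamma(\cN_r)\big).
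\end{equation}
\end{theorem}

On both sides of the annulus, $\gamma$ may be far from equilibrium and entangled with the annulus in any way. Condition \eqref{eq:hyp} takes the place of the assumption in \cite{FLS} that the annulus is empty. It reduces to that assumption when $\beta=\infty$ and $\mu<-2dJ$, since $\omega$ is then the vacuum.

\subsection{Application: Bound on signalling and state transfer}

As for spin systems \cite{BHV}, a local approximation limits the use of the gas as a quantum channel.

\begin{corollary}\label{cor}
Let $A$ be a unitary operator as in Theorem \ref{thm:loc}, and let $|t|\le r/v$. Then, for every $B$ localized in $\cB(0,2r)^c$,
\[
|\omega(A^*B_tA)-\omega(B)|\le Ce^{-r^a/3}\|B\| .
\]
\end{corollary}

So a receiver with access to the whole exterior of $\cB(0,2r)$ cannot reliably tell, before time $r/v$, whether the sender has applied $A$.

\subsection{Idea of the proof}

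We study a wall that advances at constant speed into a region in equilibrium, and we assume nothing about the state behind it. Since the wall is faster than the particles, the density just ahead of it is governed by the initial data ahead of it. We express this by operator inequalities: each error is bounded by a positive operator that is localized ahead of the wall and has small expectation in equilibrium.

When a rare event lets a signal overtake the wall, we move the wall forward by a large distance $D$. Any further failure is then caused by a region far from the first one. We show that equilibrium, in a suitable approximate sense, survives conditioning on a distant event. Hence the probabilities of successive failures multiply, even when correlations do not decay. On a much longer time scale, we can afford many jumps at the price of a small increase of the velocity. These increases are summable over the scales.

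Inductions of this type go back to \cite{FS}, and scale decompositions have given linear light cones for long-range spin systems \cite{CL,KS2}. We also use the concatenation of short-time approximations from \cite{KS}, the truncation of the dynamics by means of particle bounds from \cite{KS,KVS}, and an exponential version of the propagation observables of \cite{FLS}.

\section{A propagation bound at a moving wall}\label{sec:wall}

\subsection{Scales and cutoffs}

For $X\subset\Lambda$, let $X[\ell]$ be the set of sites of $\Lambda$ at distance at most $\ell$ from $X$. Let $\Pi_X^n$ be the projection onto $\{n_x\le n\text{ for all }x\in X\}$. Let $\Phi_X$ be the partial expectation in the vacuum of $X$. It is a unital completely positive map onto $\cA_{X^c}$, it fixes $\cA_{X^c}$, and $\Phi_X\Phi_Y=\Phi_{X\cup Y}$.

Starting from a large number $\tau_0$, we define
\begin{gather*}
M_k=\tau_k^{2d+3},\quad L_k=\tau_k^2M_k,\quad R_k=L_k^3,\quad D_k=L_k^4,\quad \tau_{k+1}=L_k^{10},\\
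\lambda_k=\tau_k^{1/2},\qquad p_k=\exp\big(-\tau_k^{1/(100(2d+5))}\big),
\end{gather*}
so that $p_{k+1}=\exp(-\tau_k^{1/10})$. Let $w_0=L_0$, let $w_k=\lambda_k$ for $k\ge1$, and put
\[
v_0=\kappa:=12dJ,\quad v_{k+1}=v_k+10w_k/\tau_k,\qquad E_0=1,\quad E_{k+1}=E_k-\tau_k^{-1/4}.
\]
For large $\tau_0$ we have $E_k\ge\frac12$ and $v_\infty:=\lim v_k\le11L_0/\tau_0$. In particular, $v_\infty\tau_k\le11L_k$ for all $k$.

When working at scale $k$, we drop the index from $\tau,M,L,R,D,\lambda,p,w$. Except in the final statements, constants $C,c>0$ are independent of $\tau_0$, $k$ and $\Lambda$, and $\tau_0$ is chosen last. We write $\poly$ for a factor bounded by $\tau^C$. A number, or an operator, is \emph{negligible} if its norm is at most $\exp(-c\tau^{1/4})$. The letter $\delta$ denotes negligible positive numbers, which may change from line to line. Note that $\poly\cdot\delta/p$ and $\delta^{1/2}$ are negligible.

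For a bond $\sigma=\{x,y\}$, let $n_\sigma=n_x+n_y$, and let $h_\sigma$ be the corresponding hopping term of $H$. It commutes with $n_\sigma$, and $|h_\sigma|\le Jn_\sigma$. A \emph{cutoff} is a function $\sM(\sigma,s)\in[0,\infty]$ that is piecewise constant in the time $s$. It defines a time-dependent Hamiltonian by the replacement
\[
h_\sigma\longrightarrow h_\sigma\one\big(n_\sigma\le\sM(\sigma,s)\big)
\]
in $H$. The value $0$ deletes the bond. A condition on $\sM$ \emph{on a set $X$} refers to all bonds that meet $X$.

These Hamiltonians preserve the finite-dimensional eigenspaces of $N$. We denote their propagators by $U_{t,s}$, and we put $U_t=U_{t,0}$ and $\alpha_{s,t}(A)=U_{t,s}^*AU_{t,s}$. The Hamiltonian and the dynamics with the constant cutoff $M_k$ are written $H^{(k)}$ and $\alpha_t^{(k)}$. Everything in this section also holds, with the same proof, when the sign of the Hamiltonians generating these evolutions is reversed.

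The next two lemmas are variants of known estimates and are proven in Appendix \ref{app:basic}.

\begin{lemma}\label{lem:LR}
There is $C_1=C_1(d,J)$ with the following property. Let $A\in\cA_X$, $\ell\ge3$ and $\Gamma=X[\ell]\setminus X$. Suppose that two cutoffs agree on $X[\ell]$ and are at most $m$ on $\Gamma$ during $[0,t]$, where $C_1mt\le\ell$. Then their dynamics satisfy
\[
\|\alpha_{0,t}(A)-\alpha'_{0,t}(A)\|\le C_1|\Gamma|\ell e^{-\ell}\|A\|.
\]
\end{lemma}

Taking $X=\cB(x,L)^c$ and $\ell=L-2$, and deleting all bonds that do not meet $X[\ell]$, we obtain for $t\le\tau$
\begin{equation}\label{eq:crude}
\|(1-\Phi_x)\alpha_{0,t}(A)\|\le\poly\cdot e^{-L}\|A\|
\end{equation}
whenever $A$ is localized outside $\cB(x,L)$ and $\sM\le M$ on $\cB(x,L)$.

\begin{lemma}\label{lem:part}
Let $0\le t\le2\tau$ and $|Z|\le\poly$, and suppose that $\sM\le e^{\lambda/2}$ on $Z$.
\begin{enumerate}[label=(\alph*)]
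\item If $\cB(x,\kappa t+\lambda)\subset Z$, then $\|\one(n_x>\tau^{d+2})U_t\Pi_Z^\tau\|\le e^{-\tau}$.
\item Suppose that, whenever $\sM'(\sigma,s)\ne\sM(\sigma,s)$, both values are at least $M$ and $\cB(x,\kappa s+\lambda)\subset Z$ for some $x\in\sigma$. Then $\|(U_t-U_t')\Pi_Z^{\tau^{d+2}}\|\le e^{-\tau}$.
\end{enumerate}
\end{lemma}

\subsection{States near equilibrium}

The following proposition contains all that we use about $\omega$. It is proven in Appendix \ref{app:eq}.

\begin{proposition}\label{prop:eq}
For $k\ge-1$, $0\le E\le1$ and $Q\subset\Lambda$ there are sets $\cS_k^E(Q)$ of normal states, nondecreasing in $E$, with the following properties. For $T\ge0$ put
\[
\av{T}^E_{k,Q}:=\sup\{\nu(T)\,|\,\nu\in\cS_k^E(Q)\}.
\]
Then, for $k\ge0$ and $\diam Q\le\tau_{k+3}$:
\begin{enumerate}[label=\textup{(E\arabic*)},start=0]
\item $\omega\in\cS_k^0(Q)$.
\item $\av{\one(n_x>\tau)}^E_{k,Q}\le\delta$ for $x\in Q$.
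\item $\av{\alpha_t^{(k)}(T)}^E_{k,Q}\le\av{T}^E_{k,Q}+\delta\|T\|$ for $0\le T\in\cA_Q$ and $|t|\le\tau$.
\item Let $Q'[\lambda]\subset Q$ and $E':=E+\tau^{-1/2}\le1$. If $P,T\ge0$ are localized in $Q'$ and $Q\setminus Q'[D/2]$, respectively, then
\[
\av{PT}^E_{k,Q}\le\tau\av{P}^{E'}_{k-1,Q'}\av{T}^{E'}_{k,Q}+\delta\|P\|\|T\|.
\]
\end{enumerate}
\end{proposition}

When $k$ and $Q$ are fixed, we write $\av{T}^E$. For $Z\subset Q$ and bounded self-adjoint $A$, not necessarily localized in $Z$, we define
\begin{equation}\label{eq:semi}
\|A\|_{Z,E}:=\inf\big\{\av{T}^E\,\big|\,T\in\cA_Z,\ \pm A\le T\big\}.
\end{equation}
This is a seminorm bounded by $\|A\|$. It decreases in $Z$ and increases in $E$. It satisfies
\begin{gather*}
|\nu(A)|\le\|A\|_{Z,E}\quad\text{for }\nu\in\cS_k^E(Q),\qquad
\|A\|_{Z,E}\le\|A'\|_{Z,E}\quad\text{if }\pm A\le A',\\
\|\Phi_VA\|_{Z,E}\le\|A\|_{Z,E}\quad\text{if }V\cap Z=\emptyset .
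\end{gather*}
Recall that $\pm A\le T$ holds if and only if $A=T^{1/2}A_0T^{1/2}$ with $A_0=A_0^*$ and $\|A_0\|\le1$.

\begin{lemma}\label{lem:cap}
Let $A=A^*$ and $0<\eps\le1$.
\begin{enumerate}[label=(\alph*)]
\item If $\|A\|\le1$ and $\pm A\le T$, then $\pm A\le\min(T+\eps,2/\eps)$.
\item If $\|A\|\le2$ and $\|\Pi A\Pi\|\le\eps$ for a projection $\Pi$, then $\pm A\le3\eps+4\eps^{-1}(1-\Pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) put $\Pi=\one(T+\eps\le2/\eps)$. In both cases, expand $\langle\xi,A\xi\rangle$ with $\xi_1=\Pi\xi$ and $\xi_2=\xi-\xi_1$, and use $2\|\xi_1\|\|\xi_2\|\le\eps\|\xi_1\|^2+\eps^{-1}\|\xi_2\|^2$.
\end{proof}

\subsection{The inductive statement}

In the next theorem the wall is the boundary of a shrinking ball $Z(s)$. The map $1-\Phi_x$ tests whether an observable ahead of the wall is influenced by a site $x$ behind it. The essential point is that the bound $P$ is localized in $Z(0)$.

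\begin{theorem}\label{thm:wall}
Let $k\ge0$, $z\in\R^d$, $Z(s):=\cB(z,R_k-v_ks)$ and $0\le s_0\le t\le\tau_k$. Let $V\cup\{x\}\subset\Lambda\setminus Z(s_0)$. Suppose that
\[
\sM(\cdot,s)=M_k\text{ on }Z(s)\text{ for }0\le s\le t,\qquad
\sM(\cdot,s)\le M_k\text{ on }\cB(x,L_k)\text{ for }s_0\le s\le t .
\]
Let $A=A^*$, $\|A\|\le1$, be localized in $\cB(z,R_k-v_kt-w_k)\cup\cB(x,L_k)^c$. Then there is $P\in\cA_{Z(0)}$ such that
\begin{equation}\label{eq:wall}
\pm\,\alpha_{0,s_0}\Phi_V(1-\Phi_x)\alpha_{s_0,t}(A)\le P,\qquad \av{P}^{E_k}_{k-1,Z(0)}\le p_k .
\end{equation}
\end{theorem}

For $k=0$ we have $w_0=L_0$, so $A$ is localized outside $\cB(x,L_0)$. By \eqref{eq:crude}, we may take $P=p_0\one$. In the rest of this section we assume the theorem at scale $k$ and prove it at scale $k+1$.

\subsection{Cutting the dynamics along a large wall}

Fix a ball $Z=\cB(z,\rho)$ with $2D\le\rho\le\tau_{k+3}$. Let $\varrho(y):=\rho-|y-z|$ be the depth of $y$, and put
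\[
Z^-:=\{\varrho>v_{k+1}\tau\},\qquad Z':=\{\varrho>v_{k+1}\tau+D\}.
\]
Let $W$ be either $\Lambda$ or a ball of radius at most $\tau_{k+3}$, and put
\[
W^+:=W[\ell],\qquad \ell:=\tau M_{k+1}L^2 .
\]
Let $0\le t\le\tau$ and $\alpha=\alpha_{0,t}$. If $W\ne\Lambda$, we assume in this and the next subsection that $\sM\le M_{k+1}$ on $W^+$.

\begin{lemma}\label{lem:cut}
Suppose that $\sM(\cdot,s)=M$ on $\{v_ks+2\lambda\le\varrho\le D\}$. There is a cutoff $\tilde\sM$, obtained from $\sM$ by deleting certain bonds that meet $\{\varrho\le12L\}$, whose dynamics $\tilde\alpha=\tilde\alpha_{0,t}$ has the following properties. Let $A=A^*$, $\|A\|\le1$, be localized in $Z^-\cup(W^+)^c$.
\begin{enumerate}[label=(\alph*)]
\item $\tilde\alpha(A)$ is localized outside $W\setminus Z$. If $W=\Lambda$, then $\tilde\sM(\cdot,s)$ depends only on the values of $\sM(\cdot,s)$ on $\{\varrho\ge v_ks+2\lambda\}$.
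\item Up to a negligible operator, $\alpha(A)-\tilde\alpha(A)$ is a sum of at most $\poly$ operators $F_i$ such that
\[
\|F_i\|\le2,\qquad\pm F_i\le P_i\in\cA_{Q_i},\qquad\av{P_i}^{E_k}_{k-1,Q_i}\le p .
\]
Here $Q_i\subset\{5\lambda<\varrho<3R\}$ is a ball of radius $R$.
\item If $A$ is localized in $Z'\cup(W^+)^c$, then $\alpha(A)-\tilde\alpha(A)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=\lceil\tau M_{k+1}\rceil$ and $t_i=it/I$, and define the increasing sets
\[
X_i:=W[3iL]\cap\{\varrho\le v_kt_i+3\lambda\},\qquad0\le i\le I.
\]
During $[t_i,t_{i+1})$ we delete all bonds that meet $X_i$. This defines $\tilde\sM$. Since $A$ is localized outside $X_I$, the operator $A_i:=\tilde\alpha_{t_i,t}(A)$ is localized outside $X_i$. Together with $v_k(t_{i+1}-t_i)\le1$, this gives (a). We have
\begin{equation}\label{eq:tele}
\alpha(A)-\tilde\alpha(A)=\sum_{i<I}\alpha_{0,t_i}\big(\alpha_{t_i,t_{i+1}}-\tilde\alpha_{t_i,t_{i+1}}\big)(A_{i+1}).
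\end{equation}
Put $V_i=X_i[\lambda]$. Ordering the sites of $V_i$, we can write
\begin{equation}\label{eq:sites}
A_{i+1}=\Phi_{V_i}A_{i+1}+\sum_{x\in V_i\setminus X_{i+1}}\Phi_{V(x)}(1-\Phi_x)A_{i+1},\qquad V(x)\subset V_i .
\end{equation}
The set $V_i\setminus X_i$ has at most $\poly$ sites, and $\sM\le M_{k+1}$ on it. Since $t_{i+1}-t_i\le1/M_{k+1}$, Lemma \ref{lem:LR}, with $X=V_i^c$ and width $\lambda-2$, shows that the first term of \eqref{eq:sites} contributes negligibly to \eqref{eq:tele}.

Every other term contributes the difference of two operators of the form appearing in \eqref{eq:wall}, with $s_0=t_{i+1}$. Their cutoffs are $\sM$ up to time $t_{i+1}$ or $t_i$, and $\tilde\sM$ afterwards. We verify the hypotheses of Theorem \ref{thm:wall}.

Let $x\in V_i\setminus X_{i+1}$. Then $\cB(x,L+1)\subset W[3(i+1)L]$, and hence $0<\varrho(x)\le v_kt_i+4\lambda$. At a time $s\ge t_{i+1}$, a bond meeting $\cB(x,L)$ is therefore either deleted or contained in $\{v_ks+2\lambda\le\varrho\le D\}$. So $\tilde\sM\le M$ on $\cB(x,L)$ at these times. In case (c), $A$ is localized outside this ball, and \eqref{eq:crude} completes the proof of (c).

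For (b), let $z_x$ be the point of depth $R+5\lambda$ on the segment from $z$ to $x$. Then
\[
Z(s):=\cB(z_x,R-v_ks)\subset\{v_ks+5\lambda<\varrho<3R\}.
\]
Hence $\sM=\tilde\sM=M$ on $Z(s)$, and $V_i\cap Z(t_{i+1})=\emptyset$.

It remains to check the localization of $A$. Since $\cB(x,L)\subset W^+$, it suffices to consider $y\in Z^-\cap\cB(x,L)$. Write $y-z_x=u\xi+y^\perp$, where $\xi$ is the unit vector in the direction of $x-z$ and $y^\perp\perp\xi$. Then $|y^\perp|\le L$ and $R/2\le u\le R+5\lambda-\varrho(y)$. Using $\varrho(y)>v_k\tau+10w$ and $\lambda\le w$, we get
\[
|y-z_x|\le u+L^2/R<R-v_kt-w .
\]
Thus Theorem \ref{thm:wall} applies and gives (b).
\end{proof}

\subsection{Estimates for one time step}

Fix $Q\supset Z$ with $\diam Q\le\tau_{k+3}$, and fix $E\ge0$ with $E':=E+\tau^{-1/2}\le E_k$. Put $q:=p^{1/6}$. In the next lemma the errors are measured by the size of $A$ in the deeper region $Z'$. This is what makes successive errors multiply.

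\begin{lemma}\label{lem:step}
Suppose that $M\le\sM\le e^{\lambda/2}$ on $Z$. Then every bounded $A=A^*$ satisfies
\begin{equation}\label{eq:I}
\|\alpha(A)\|_{Z,E}\le\|A\|_{Z^-,E}+q^2\|A\|_{Z',E'}+\delta\|A\|.
\end{equation}
If $A$ is localized in $Z^-\cup(W^+)^c$, then
\begin{equation}\label{eq:II}
\|(1-\Phi_{W\setminus Z})\alpha(A)\|_{Z,E}\le q^2\|A\|_{Z',E'}+\delta\|A\|.
\end{equation}
If $A$ is localized in $Z'\cup(W^+)^c$, then
\begin{equation}\label{eq:III}
\|(1-\Phi_{W\setminus Z})\alpha(A)\|_{Z,E}\le\delta\|A\|.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\|A\|=1$. We proceed in three steps.

\medskip\noindent\textbf{Step 1.} Lower $\sM(\cdot,s)$ to $M$ on $\{\varrho\ge v_ks+2\lambda\}$. Since $v_k\ge\kappa$, Lemma \ref{lem:part}(b) applies. By Lemma \ref{lem:cap}(b) with $\Pi=\Pi_Z^\tau$, and by (E1), the resulting change of $\alpha(A)$ is negligible in $\|\cdot\|_{Z,E}$. We may therefore work with the lowered cutoff. Lemma \ref{lem:cut} now applies, and its parts (a) and (c) give \eqref{eq:III}.

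\medskip\noindent\textbf{Step 2.} We claim that, for $A$ localized in $Z^-\cup(W^+)^c$,
\begin{equation}\label{eq:star}
\|\alpha(A)-\tilde\alpha(A)\|_{Z,E}\le\poly\cdot p\,\|A\|_{Z',E'}+\delta\|A\|.
\end{equation}
By Lemma \ref{lem:cut}(a), this implies \eqref{eq:II}.

For $0<\eps\le1$, Lemma \ref{lem:cap}(a) gives $S\in\cA_{Z'}$ with
\begin{equation}\label{eq:S}
\pm A\le S,\qquad\eps\le S\le2/\eps,\qquad\av{S}^{E'}\le\|A\|_{Z',E'}+2\eps .
\end{equation}
Write $A=S^{1/2}A_0S^{1/2}$. Then $\|A_0\|\le1$, and $A_0$ is again localized in $Z^-\cup(W^+)^c$. Apply Lemma \ref{lem:cut}(b) to $A_0$. By Lemma \ref{lem:cap}(a), we may arrange that $\|P_i\|\le C/p$, at the price of replacing the bound $p$ by $Cp$.

On $Z'[L]$, both $\sM$ and $\tilde\sM$ equal $M$. By Lemma \ref{lem:LR}, there is $G\ge0$, localized in $Z'[L+1]$, which differs from each of $\alpha(S^{1/2})$, $\tilde\alpha(S^{1/2})$ and $\alpha^{(k)}_t(S^{1/2})$ by at most $\delta\eps^{-1/2}$ in norm. The set $Z'[L+1]$ has distance more than $D/2$ from every $Q_i$. Hence
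\[
\pm\big(\alpha(A)-\tilde\alpha(A)\big)\le\sum_iP_iG^2+\delta/\eps ,
\]
and the right side belongs to $\cA_Z$. By (E3) and (E2),
\[
\av{P_iG^2}^E\le C\tau p\av{G^2}^{E'}+\delta/\eps\le C\tau p\av{S}^{E'}+\delta/\eps .
\]
Summing over $i$ and choosing $\eps=\delta^{1/2}$ proves \eqref{eq:star}.

\medskip\noindent\textbf{Step 3.} Let $A$ be arbitrary and let $\pm A\le T\in\cA_{Z^-}$. Choose $S$ as in \eqref{eq:S}, with a new $\eps$, and put
\[
\hat T:=S^{1/2}\min\big(S^{-1/2}TS^{-1/2}+p^{1/2},\,2p^{-1/2}\big)S^{1/2}\in\cA_{Z^-}.
\]
By Lemma \ref{lem:cap}(a),
\[
\pm A\le\hat T,\qquad\hat T\le T+p^{1/2}S,\qquad\hat T\le2p^{-1/2}S .
\]
We apply \eqref{eq:star} to $\hat T$ with $W=\Lambda$, once for $\sM$ and once for the constant cutoff $M$. By Lemma \ref{lem:cut}(a), both give the same $\tilde\alpha$. In both cases the right side of \eqref{eq:star} is at most $\eta:=\poly\cdot p^{1/2}\av{S}^{E'}+\delta/\eps$. Since $0\le\tilde\alpha(\hat T)\in\cA_Z$, we obtain with the help of (E2)
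\begin{align*}
\|\alpha(A)\|_{Z,E}\le\|\alpha(\hat T)\|_{Z,E}
&\le\av{\tilde\alpha(\hat T)}^E+\eta
\le\av{\alpha_t^{(k)}(\hat T)}^E+2\eta\\
&\le\av{T}^E+p^{1/2}\av{S}^{E'}+2\eta+\delta/\eps .
\end{align*}
Choosing $\eps=\delta^{1/2}$ and taking the infimum over $T$ proves \eqref{eq:I}.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:wall}}

Let $z,s_0,t,x,V,\sM,A$ be as in the theorem at scale $k+1$, and put $Q=Z(0)$. Choose times $0=t_0<\dots<t_n=t$, with $t_{j_0}=s_0$, whose increments equal $\tau$ except for at most two shorter ones. Then $t_j\le j\tau\le t_j+2\tau$ and $n\le\poly$. Put $\alpha_j=\alpha_{t_j,t_{j+1}}$ and $m_*=\lceil\tau^{1/10}\rceil$. The region ahead of the wall after $j$ steps and $m$ jumps is
\[
Z_{j,m}:=\cB\big(z,R_{k+1}-jv_{k+1}\tau-(m+1)D\big),\qquad0\le m\le m_* .
\]
We have $Z_{j,m}\subset Z(s)$ for $s\le(j+1)\tau$. Thus $\sM=M_{k+1}$ on $Z_{j,m}$ during the $j$th step, and Lemma \ref{lem:step} applies with
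\[
Z=Z_{j,m},\qquad Z^-=Z_{j+1,m},\qquad Z'=Z_{j+1,m+1}.
\]

For $m<m_*$, let $\|\cdot\|_{j,m}$ be the seminorm \eqref{eq:semi} for $Z_{j,m}$ and $E=E_{k+1}+m\tau^{-1/2}$. Note that $E'\le E_k$. Let $\|\cdot\|_{j,m_*}$ be the operator norm. These seminorms increase with $m$. Define
\[
[B]_{j,m}:=\max_{m\le l\le m_*}q^l\|B\|_{j,l}.
\]
Since $\delta q^{-m_*}\le q$, estimate \eqref{eq:I} gives
\begin{equation}\label{eq:back}
[\alpha_j(B)]_{j,m}\le(1+2q)[B]_{j+1,m}.
\end{equation}
Moreover, $(1+2q)^n\le2$.

For $j\ge j_0$, put
\[
W_j:=\cB\big(x,1+(j-j_0)\ell\big),\qquad Y_{j,m}:=W_j\setminus Z_{j,m},\qquad Y_{j,-1}:=\emptyset,
\]
and $\Phi_{j,m}:=\Phi_{Y_{j,m}}$. For $j<n$ we have $W_j^+\subset W_{j+1}\subset\cB(x,L_{k+1})$, so the assumption on $W$ holds for $W=W_j$. Let
\[
\Psi_j:=\Phi_V(1-\Phi_x)\alpha_{s_0,t_j}.
\]
For $-1\le m<m_*$, let $\theta_{j,m}$ be the smallest constant such that
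\[
[\Psi_j(B)]_{j_0,0}\le\theta_{j,m}[B]_{j,m+1}\quad\text{for all }B=B^*\text{ localized outside }Y_{j,m}.
\]
The set $V\cup\{x\}$ does not meet $Z_{j_0,0}$. So \eqref{eq:back} gives $\theta_{j,-1}\le4$. For $m\ge0$ we have $x\in Y_{j_0,m}$, and hence $\theta_{j_0,m}=0$. We claim that
\begin{equation}\label{eq:rec}
\theta_{j+1,m}\le(1+2q)\theta_{j,m}+3\theta_{j,m-1}+24,\qquad0\le m<m_* .
\end{equation}

To see this, let $B$ be localized outside $Y_{j+1,m}$, with $[B]_{j+1,m+1}=1$. Put $F=(1-\Phi_{j,m})\alpha_j(B)$ and decompose $\alpha_j(B)=B_1+B_2+B_3$, where
\[
B_1=\Phi_{j,m}\alpha_j(B),\qquad B_2=\Phi_{j,m-1}F,\qquad B_3=(1-\Phi_{j,m-1})F .
\]
The operator $B_1$ is localized outside $Y_{j,m}$. By \eqref{eq:back}, $[B_1]_{j,m+1}\le1+2q$ and $[F]_{j,m+1}\le3$. By \eqref{eq:II}, $q^m\|F\|_{j,m}\le2q$. Hence $[F]_{j,m}\le3$. It follows that $B_2$, which is localized outside $Y_{j,m-1}$, satisfies $[B_2]_{j,m}\le3$. It also follows that $[B_3]_{j,m}\le6$.

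If $m=0$, then $B_3=0$. If $m\ge1$, we have $B_3=(1-\Phi_{j,m-1})\alpha_j(B)$, and \eqref{eq:III} with $Z=Z_{j,m-1}$ gives
\[
\|B_3\|_{j,l}\le\|B_3\|_{j,m-1}\le\delta q^{-m_*}\le1\qquad\text{for }l<m .
\]
So $[B_3]_{j,0}\le6$. Applying $\Psi_j$ to the three terms proves \eqref{eq:rec}.

By induction on $m$, \eqref{eq:rec} yields $\theta_{j,m}\le4(18n)^{m+1}$. The given observable $A$ is localized outside $Y_{n,m_*-1}$, because $2v_{k+1}\tau+m_*D\le L^5=w_{k+1}$. Also $[A]_{n,m_*}\le q^{m_*}$. Using \eqref{eq:back} for the first $j_0$ steps, we conclude that
\[
\|\alpha_{0,s_0}\Psi_n(A)\|_{0,0}\le8(18nq)^{m_*}<e^{-m_*}\le p_{k+1}.
\]
This is \eqref{eq:wall} at scale $k+1$. Theorem \ref{thm:wall} is proven, and Lemmas \ref{lem:cut} and \ref{lem:step} hold at every scale. \qed

\section{Proof of Theorems \ref{thm:LR} and \ref{thm:loc}}\label{sec:main}

We first prove Theorem \ref{thm:loc}, with $v:=100v_\infty$. We may assume that $A=A^*$, $\|A\|=1$ and $t\ge0$. Since $\gamma(\one)\le K$, the case $r<\tau_1$ is covered by the constant $C$. Otherwise we work at the scale $k$ for which
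\[
\tau_{k+1}\le r<\tau_{k+2}.
\]
Then $r\le\poly$ and $D\le r^{2/5}$. With $n=\lceil t/\tau\rceil$, we have $nv_{k+1}\tau\le r/50$. We take $Q=\cB(0,2r)$ and $E=0$, and drop $E$ from the notation.

\subsection{Introducing a cutoff}

Let $M_*=e^{\lambda/2}$. Consider the two time-independent cutoffs that equal $M_*$ on the bonds contained in $\cB(0,2r)$ and equal $\infty$, respectively $0$, on all other bonds. Denote their dynamics by $\alpha_t^1$ and $\alpha_t^2$.

For every cutoff and $|s|\le t$, we show in Appendix \ref{app:basic} that
\begin{equation}\label{eq:Nr}
\|e^{\cN_r/2}U_se^{-\cN_r}\|\le1 .
\end{equation}
Hence, up to an error $e^{-M_*/20}$, the propagator $U_t$ maps the spectral subspace $\{\cN_r\le M_*/20\}$ into $\{\cN_r\le M_*/5\}$. The operator $A$ maps the latter into $\{\cN_r\le M_*/4\}$. On this last subspace, introducing the cutoff $M_*$ changes $U_{\pm t}$ by at most $\poly\cdot M_*e^{-M_*/4}$. This follows from Duhamel's formula, \eqref{eq:Nr}, and $n_\sigma\le\cN_r$ for $\sigma\subset\cB(0,2r)$. By Markov's inequality we obtain
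\begin{equation}\label{eq:top}
\gamma\big(|A_t-\alpha_t^1(A)|^2\big)+\gamma\big(|[A_t]_r-\alpha_t^2(A)|^2\big)\le\frac{C}{M_*}\big(K+\gamma(\cN_r)\big).
\end{equation}
It remains to estimate $\Delta:=\alpha_t^1(A)-\alpha_t^2(A)$.

\subsection{Rare events in the annulus stay rare}

Let $1.4r\le|y|\le1.6r$, $2D\le\rho\le r/5$, $|s|\le t$ and $\iota\in\{1,2\}$. Applying \eqref{eq:I} at most $n$ times, we find for every bounded $F=F^*$
\begin{equation}\label{eq:pull}
\|\alpha_s^\iota(F)\|_{\cB(y,\rho+r/50)}\le\|F\|_{\cB(y,\rho)}+q\|F\|.
\end{equation}
All these balls lie in the annulus of \eqref{eq:hyp}. For any subset $Z$ of the annulus, we have $|\gamma(F)|\le K\|F\|_Z$ by (E0). We also have $\|AFA\|_Z\le\|F\|_Z$, because $A$ commutes with $\cA_Z$. Finally,
\[
\alpha_t^\iota(A)\,F\,\alpha_t^\iota(A)=\alpha_t^\iota\big(A\,\alpha_{-t}^\iota(F)A\big).
\]
At most three applications of \eqref{eq:pull} therefore give
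\begin{equation}\label{eq:rare}
\gamma\big(X\alpha_s^\iota(P)X\big)\le K\big(\av{P}+3q\|P\|\big)
\end{equation}
for all $0\le P\in\cA_{\cB(y,2D)}$ and $X\in\{\one,\alpha_t^1(A),\alpha_t^2(A)\}$.

\subsection{Comparison of the two dynamics and conclusion of the proof}

Put $t_j=\min(j\tau,t)$, $\rho_j=1.5r-jv_{k+1}\tau$ and $\eps=q^{1/2}$. In the $j$th time step we use the ball $Z=\cB(0,\rho_j)$ and its depth function $\varrho$, and we count the time $s$ from $t_j$.

First lower the cutoff to $M$ on $\{v_ks+2\lambda\le\varrho\le D\}$. We apply Lemma \ref{lem:part}(b) to the shell $\{0<\varrho<2D\}$, and then Lemma \ref{lem:cap}(b). The change $F_0$ in the evolution of a self-adjoint operator of norm one satisfies
\[
\pm F_0\le3\eps+4\eps^{-1}\sum_{0<\varrho(y)<2D}\one(n_y>\tau).
\]
Next apply Lemma \ref{lem:cut} with $W=\Lambda$. This gives a dynamics $\tilde\alpha_j$ which maps $\cA_{\cB(0,\rho_{j+1})}$ into $\cA_{\cB(0,\rho_j)}$ and is the same for $\iota=1,2$. Let $A_n=A$ and $A_j=\tilde\alpha_j(A_{j+1})$. Then
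\[
\alpha_t^\iota(A)-A_0=\sum_{j<n}\alpha^\iota_{t_j}\big(\alpha^\iota_{t_{j+1}-t_j}(A_{j+1})-A_j\big),\qquad\iota=1,2 .
\]
We modify the operators $P_i$ of Lemma \ref{lem:cut}(b) by Lemma \ref{lem:cap}(a), and estimate them by (E3) with $T=\one$. For $F_0$ we use (E1). This shows that $\pm\Delta\le\cT$, where $\cT$ is a sum of at most $\poly$ operators $\alpha_s^\iota(P)$ of the type considered in \eqref{eq:rare}, with
\[
\av{P}\le\poly\cdot\eps,\qquad\|P\|\le C/\eps .
\]
By \eqref{eq:rare}, both $\gamma(\cT)$ and $\gamma(\Delta\cT\Delta)$ are at most $\poly\cdot K\eps$. Writing $\Delta=\cT^{1/2}\Delta_0\cT^{1/2}$ with $\|\Delta_0\|\le1$ and using the Cauchy-Schwarz inequality, we get
\[
\gamma(\Delta^2)\le\gamma(\Delta\cT\Delta)^{1/2}\gamma(\cT)^{1/2}\le\poly\cdot Kp^{1/12}.
\]
Since $r<\tau^{100(2d+5)^2}$, this estimate and \eqref{eq:top} imply \eqref{eq:loc} with some $a=a(d)>0$. \qed

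\begin{proof}[Proof of Theorem \ref{thm:LR}]
Using (E0) and (E1) at all scales, we find $\omega(n_x)\le C$, and hence $\omega(\cN_r)\le Cr^d$. Let $\|B\|=1$ and $F=A_t-[A_t]_r$. Then $[A_t,B]=FB-BF$. Both $\omega$ and $\gamma=\omega(B^*\,\cdot\,B)$ satisfy \eqref{eq:hyp} with $K=1$, and $\gamma(\cN_r)\le\omega(\cN_r+N_Y)$. So \eqref{eq:LR} follows from Theorem \ref{thm:loc} after decreasing $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By stationarity, $\omega(A^*B_tA)=\omega(A_{-t}^*BA_{-t})$. The unitary $[A_{-t}]_r$ commutes with $B$. The difference to be estimated is therefore at most $2\|B\|\,\omega(|A_{-t}-[A_{-t}]_r|^2)^{1/2}$, and Theorem \ref{thm:loc} applies.
\end{proof}

\appendix

\section{Basic propagation estimates}\label{app:basic}

\begin{proof}[Proof of Lemma \ref{lem:LR}]
We compare each of the two dynamics with the dynamics $\alpha^0$ that retains only the bonds contained in $X[\ell]$. For a bond $\sigma$, let $c_\sigma(s)$ be the supremum of $\|[O,\alpha^0_{s,t}(A)]\|$ over $O\in\cA_\sigma$ with $\|O\|\le1$. By Duhamel's formula, the difference is at most $Jm\sum_\sigma\int_0^tc_\sigma(s)\,ds$, where the sum runs over the at most $2d|\Gamma|$ bonds leaving $X[\ell]$.

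If $\sigma\cap X=\emptyset$, the usual Lieb-Robinson inequality, in the interaction picture for the on-site terms \cite{NRSS}, reads
\[
c_\sigma(s)\le2Jm\sum_{\sigma'\cap\sigma\ne\emptyset}\int_s^tc_{\sigma'}(s')\,ds' .
\]
Starting from a bond leaving $X[\ell]$, we can iterate this $n=\lfloor\ell\rfloor-1$ times. We obtain $c_\sigma\le2\|A\|(8dJmt)^n/n!$, and the lemma follows.
\end{proof}

For the particle bounds, let $f_s:\Lambda\to[0,1]$ be Lipschitz in $s$, and put $\mathrm d\Gamma(f)=\sum_yf(y)n_y$ and $\psi_s=e^{\mathrm d\Gamma(f_s)}U_s\psi$. Conjugation by $e^{\mathrm d\Gamma(f)}$ multiplies $b_y^*b_{y'}$ by $e^{f(y)-f(y')}$. Since $|\sinh u|\le2|u|$ for $|u|\le1$, we have in each sector of fixed $N$
\begin{equation}\label{eq:CT}
\frac12\frac{d}{ds}\|\psi_s\|^2\le\Big\langle\psi_s,\Big(\mathrm d\Gamma(\partial_sf_s)+2J\!\!\sum_{\sigma=\{y,y'\}}\!\!|f_s(y)-f_s(y')|\min\big(n_\sigma,\sM(\sigma,s)\big)\Big)\psi_s\Big\rangle .
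\end{equation}
For $f_s(y)=e^{-\kappa s/r}e^{-(|y|-2r)_+/r}$ the right side is nonpositive. This proves \eqref{eq:Nr}, because there $\kappa t/r\le1/100$.

\begin{proof}[Proof of Lemma \ref{lem:part}]
Let $\cB(x,\kappa t+\lambda)\subset Z$, let $\phi(u)=(1+e^u)^{-1}$, and take
\[
f_s(y)=\big(\phi(|y-x|-\kappa(t-s))-e^{-\lambda}\big)_+ .
\]
This function is supported in $\cB(x,\kappa t+\lambda)$. We have $|\phi(u')-\phi(u)|\le e|\phi'(u)|$ for $|u'-u|\le1$, and $\kappa\ge4edJ$. So the bonds contained in the support of $f_s$ are compensated in \eqref{eq:CT} by the time derivative.

On a bond leaving the support, $f_s\le e^{1-\lambda}$ and $\sM\le e^{\lambda/2}$. These bonds contribute at most $C\tau^de^{-\lambda/2}\|\psi_s\|^2$. Hence $\|\psi_t\|\le2\|\psi_0\|$. Since $f_t\ge1/5$ on $\{x\}[1]$, we obtain
\[
\big\|e^{N_{\{x\}[1]}/5}\,U_t\Pi_Z^n\big\|\le2e^{C\tau^dn}.
\]
With $n=\tau$ this gives (a). For (b), Duhamel's formula bounds $\|(U_t-U'_t)\Pi_Z^n\|$ by the time integral of $J\sum_\sigma\|n_\sigma\one(n_\sigma>M)U_s\Pi_Z^n\|$, summed over the bonds on which the cutoffs differ. It remains to take $n=\tau^{d+2}$ and to recall that $M=\tau^{2d+3}$.
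\end{proof}

We call $B\in\cA_S$ \emph{$k$-tame} if $B=\Pi_S^{2\tau_k}B\Pi_S^{2\tau_k}$.

\begin{lemma}\label{lem:tame}
Let $B\in\cA_S$ be $k$-tame, with $\|B\|\le1$ and $|S|\le\poly$. Then, for $|t|\le2\tau$,
\[
\big\|\big(\alpha_t^{(k+1)}(B)-\alpha_t^{(k)}(B)\big)\Pi^\tau_{S[3L]}\big\|\le e^{-\tau/2}.
\]
\end{lemma}

\begin{proof}
Let $U$ be the propagator over time $t$ for the cutoff $M_{k+1}$. Let $U'$ be obtained by lowering the cutoff to $M$ on $S[L]$. By Lemma \ref{lem:LR}, $\|U'^*BU'-\alpha^{(k)}_t(B)\|\le\poly\cdot e^{-L}$. Put $\Pi=\Pi_{S[2L]}^{\tau^{d+2}}$. By Lemma \ref{lem:part}, the operators
\[
(U-U')\Pi,\qquad(U^*-U'^*)\Pi,\qquad(1-\Pi)U\Pi^\tau_{S[3L]}
\]
have norm at most $\poly\cdot e^{-\tau}$. Since $B\Pi=\Pi B\Pi$, the lemma follows.
\end{proof}

\section{Proof of Proposition \ref{prop:eq}}\label{app:eq}

\subsection{Large occupation numbers}\label{sec:tail}

Removing a boson from a site with $n$ particles lowers the energy by about $gn$. We turn this into a tail bound that will be used at both zero and positive temperature.

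For large real $n$, let $\chi$ be the continuous piecewise linear function that equals $1$ on $[n,n+\sqrt n]$, vanishes outside $[n-\sqrt n,n+2\sqrt n]$, and is linear in between. Put
\[
B=B_n:=n^{-1/2}b_x\chi(n_x),\qquad B':=[H,B]+gnB .
\]
The commutators of $b_x\chi(n_x)$ with $b_x$ and $b_x^*$ have norm $O(\sqrt n)$, and $|n_x-n|\le2\sqrt n$ on the support of $\chi$. Hence
\begin{equation}\label{eq:B'}
|B'|^2\le Cn\one(n_x\ge n-2\sqrt n)+C\sum_{|y-x|=1}n_y\one(n_y\ge n).
\end{equation}

We write $\hat f(\epsilon)=\int f(t)e^{it\epsilon}dt$. Fix an entire function $\zeta$ with $\int\zeta=1$, with $\hat\zeta$ supported in $[-g/2,g/2]$, and with
\[
|\zeta(z)|\le C\exp\big(g|\Im z|/2-2|z|^{1/2}\big).
\]
One can take for $\hat\zeta$ a bump function of Gevrey order $3/2$. Put $f(t)=e^{ignt}n\zeta(nt)$. Then $\hat f$ is supported in $(-\infty,-gn/2]$, and
\begin{equation}\label{eq:Bf}
\int f(t)B_t\,dt-B=i\int n\zeta(nt)\int_0^te^{igns}B'_s\,ds\,dt .
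\end{equation}
The same identity holds with $H^{(k)}$ in place of $H$.

Given a set $\cS$ of states and $\bar n\le\infty$, let
\[
m_x(n):=\sup_{\nu\in\cS}\nu\big(n_x\one(n\le n_x\le\bar n)\big).
\]
In both cases below we shall show, for all sufficiently large $n\le\bar n$, that
\begin{equation}\label{eq:key}
\sup_{\nu\in\cS}\nu(|B_n|^2)\le Cn^{-2}\max_{|y-x|\le1}m_y(n-2\sqrt n)+Ce^{-cn}+\delta .
\end{equation}
Here either $\bar n=\tau$, or $\bar n=\infty$ and $\delta=0$.

Let $n^{(0)}=n$ and $n^{(i+1)}=n^{(i)}+\sqrt{n^{(i)}}$. We multiply \eqref{eq:key} at $n^{(i)}$ by $n^{(i)}$ and sum over $n^{(i)}\le\bar n$. Since $\sum_i1/n^{(i)}\le Cn^{-1/2}$, we obtain
\begin{equation}\label{eq:mrec}
m_x(n)\le Cn^{-1/2}\max_{|y-x|\le1}m_y(n-2\sqrt n)+Ce^{-cn}+\delta .
\end{equation}
If \eqref{eq:key} holds at all sites within distance $\sqrt n$ of $x$, then $\lfloor\sqrt n/4\rfloor$ iterations give
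\begin{equation}\label{eq:tail}
m_x(n)\le Ce^{-\sqrt n}\Big(1+\max_{|y-x|\le\sqrt n}m_y(n/4)\Big)+\delta .
\end{equation}

\subsection{Ground states}

Shift $H$ so that its lowest eigenvalue is $0$. For all $k$ and $Q$, let $\cS_k^E(Q)$ be the set of states supported in the finite-dimensional spectral subspace $\{H\le E\}$. Then (E0) holds.

\begin{proof}[Proof of \textup{(E1)} and \textup{(E2)}]
Take $\cS=\cS_k^1(Q)$ and $\bar n=\infty$. For $gn>2$, the first term in \eqref{eq:Bf} annihilates the invariant subspace $\{H\le1\}$. Therefore
\[
\|B\one(H\le1)\|\le Cn^{-1}\|B'\one(H\le1)\|,
\]
and \eqref{eq:B'} gives \eqref{eq:key} with $\delta=0$. We have $m_y(n-2\sqrt n)\le m_y(n)+n$. So \eqref{eq:mrec}, at a fixed large $n$, bounds the finite number $\max_xm_x(n)$ independently of $\Lambda$. Now \eqref{eq:tail} gives
\begin{equation}\label{eq:gtail}
m_x(n)\le Ce^{-\sqrt n}\qquad\text{for all }x\text{ and }n,
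\end{equation}
which implies (E1).

By Lemma \ref{lem:LR}, removing the cutoff on the bonds that do not meet $Q[L]$ changes $\alpha_t^{(k)}(T)$ by at most $\delta\|T\|$. By Duhamel's formula and \eqref{eq:gtail}, the resulting propagator differs negligibly from $e^{-itH}$ on $\{H\le1\}$. Since $e^{-itH}$ preserves $\{H\le E\}$, (E2) follows.
\end{proof}

\begin{proof}[Proof of \textup{(E3)}]
We use the Gaussian filter from the proofs of exponential clustering \cite{HK,NS}. The difference $E'-E$ plays the role of the gap.

Let $\|P\|=\|T\|=1$, and let $\psi$ be a unit vector in $\{H\le E\}$. By (E1), we may replace $P$ by the tame operator $B=\Pi_{Q'}^\tau P\Pi_{Q'}^\tau$. Put $\eta=\av{P}^{E'}\av{T}^{E'}$ and $u(t)=\langle\psi,TB_t\psi\rangle$. We have to bound $u(0)$.

For large $k'$ we have $B_t\psi=\alpha_t^{(k')}(B)\psi$. Summing Lemma \ref{lem:tame} over all scales $k'\ge k$ and using \eqref{eq:gtail}, we see that $(B_t-\alpha_t^{(k)}(B))\psi$ is negligible for $|t|\le\tau$. By Lemma \ref{lem:LR}, so is $[T,\alpha_t^{(k)}(B)]$. Hence $|\Im u(t)|\le\delta$ for $|t|\le\tau$.

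Write $u=u_1+u_2$, where
\[
u_2(z)=\big\langle T\psi,\,e^{izH}\one(H>E')Be^{-izH}\psi\big\rangle .
\]
On the real axis, $|u_1|\le\eta+\delta$. Hence $|\Im u_2(t)|\le\eta+\delta$ for $|t|\le\tau$. The function $u_2$ is analytic in the upper half-plane. There it satisfies $|u_2(z)|\le\exp(-\tau^{-1/2}\Im z)$ and, by \eqref{eq:gtail},
\[
|u_2'(z)|\le\|[H,B]\one(H\le1)\|\le\poly .
\]
Let $s=e^{-\sqrt\tau}$ and
\[
G(z)=\frac{\exp(-\tau^{-3/2}(z-is)^2)}{2\pi i(z-is)} .
\]
Shift the contour in $\int_\R Gu_2$ to $\Im z=\tau/2$, and the contour in $\int_\R G(z)\overline{u_2(\bar z)}\,dz$ to $\Im z=-\tau/2$. The shifted integrals are $O(e^{-\sqrt\tau/4})$, and only the first shift crosses the pole. Thus
\[
|u_2(is)|\le2\int_\R|G|\,|\Im u_2|+\delta\le C\sqrt\tau\,\eta+\delta,
\]
because $\int_\R|G|\le C\sqrt\tau$ and $\int_{|t|>\tau}|G|\le Ce^{-\sqrt\tau}$. Since $u_2(0)-u_2(is)$ is negligible, (E3) follows.
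\end{proof}

\subsection{Positive temperature}

Here we use an approximate local form of the Kubo-Martin-Schwinger (KMS) condition. Its stability under conditioning is close in spirit to the local Markov property of spin systems \cite{CR}.

Call $(f,f^\beta)\in L^1(\R)^2$ a \emph{KMS pair} if $\hat f(\epsilon)=e^{-\beta\epsilon}\widehat{f^\beta}(\epsilon)$. Expanding in eigenvectors of $H$ shows that the Gibbs state satisfies
\[
\int f(t)\,\omega(AB_t)\,dt=\int f^\beta(t)\,\omega(B_tA)\,dt .
\]
Put $\varpi_k(t)=\exp\big((|t|-\tau_k)_+^{1/2}\big)$. Let $\cS_k(Q,\eta)$ be the set of normal states $\nu$ with the following two properties:
\begin{enumerate}[label=(\alph*)]
\item $\nu(\one(n_x>\tau_k))\le\eta$ for all $x\in Q$.
\item For all KMS pairs, all $A\in\cA_Q$ and all $k$-tame $B\in\cA_S$, where $S\subset Q$ and $\|A\|,\|B\|\le1$,
\[
\Big|\int\Big(f(t)\,\nu\big(A\alpha_t^{(k)}(B)\big)-f^\beta(t)\,\nu\big(\alpha_t^{(k)}(B)A\big)\Big)dt\Big|\le\eta\int(|f|+|f^\beta|)\varpi_k .
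\]
\end{enumerate}
For all $E$, we define $\cS_k^E(Q):=\cS_k(Q,\eta_k)$ with $\eta_k=\exp(-\tau_k^{1/4})$. We let $\cS^E_{-1}(Q)$ consist of all normal states. Then (E1) holds by definition, and (E3) is trivial for $k=0$.

\begin{proof}[Proof of \textup{(E2)}]
We show that, if $\nu\in\cS_k(Q,\eta)$ with $\eta$ negligible, then
\begin{equation}\label{eq:stat}
|\nu(\alpha_t^{(k)}(T))-\nu(T)|\le\delta\|T\|\qquad\text{for }T\in\cA_Q,\ |t|\le\tau .
\end{equation}
Let $\Omega=\eta^{-1/2}$ and consider the KMS pair with
\[
\widehat{f^\beta}(\epsilon)=e^{-\epsilon^2/\Omega^2}\,\frac{e^{it\epsilon}-1}{1-e^{-\beta\epsilon}} .
\]
Both $f$ and $f^\beta$ are bounded by $C\Omega\tau$. Shifting the Fourier integral to $\Im\epsilon=\pm\pi/\beta$ shows that, at the point $s$, they are also bounded by $C\Omega e^{-\pi(|s|-\tau)/\beta}$. Hence $\int(|f|+|f^\beta|)\varpi_k\le C\Omega\tau^2$.

The function $f^\beta-f$ is the difference of two normalized Gaussians of width $O(1/\Omega)$, centered at $t$ and at $0$. A tame $B$ of norm at most one satisfies $\|[H^{(k)},B]\|\le\poly$. So (b), with $A=\one$, gives
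\[
|\nu(\alpha_t^{(k)}(B))-\nu(B)|\le C\eta\Omega\tau^2+\poly/\Omega\le\delta .
\]
We apply this to $\Pi=\Pi_Q^{2\tau}$ and to $\Pi T\Pi$. The first case and (a) show that $1-\Pi$ has negligible expectation at both times. Then \eqref{eq:stat} follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of \textup{(E3)} for $k\ge1$]
Let $\nu\in\cS_k(Q,\eta_k)$ and $\|T\|\le1$. Put $T_1=T+\eta_k^{1/2}$, and define the conditioned state
\[
\nu':=\nu\big(T_1^{1/2}\,\cdot\,T_1^{1/2}\big)/\nu(T_1).
\]
Since $\nu(PT)\le\nu(T_1)\nu'(P)$, it suffices to prove that
\begin{equation}\label{eq:closed}
\nu'\in\cS_{k-1}(Q',\eta_{k-1}).
\end{equation}

\medskip\noindent\textbf{Step 1.} We have $\nu'\in\cS_k(Q'[\lambda],C\eta_k^{1/2})$. Indeed, (a) is immediate. For (b), let $A$ and $B$ be localized in $Q'[\lambda]$. Then
\[
\|[T_1^{1/2},\alpha_t^{(k)}(B)]\|\le\eta_k\varpi_k(t).
\]
This follows from Lemma \ref{lem:LR} for $|t|\le2\tau$ and is trivial for $|t|>2\tau$. Now apply (b) for $\nu$ with $T_1A$ in place of $A$, and divide by $\nu(T_1)\ge\eta_k^{1/2}$. In particular, $\nu'$ satisfies \eqref{eq:stat} on $Q'[\lambda]$.

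\medskip\noindent\textbf{Step 2.} We improve the bound on the occupation numbers, using Section \ref{sec:tail} with $\cS=\{\nu'\}$, $\bar n=\tau$, and $H^{(k)}$ in place of $H$. Let $\{x\}[1]\subset Q'[\lambda]$ and $n\le\tau$. Then $B=B_n$ is $k$-tame and $\|B\|\le2$.

The function $f$ in \eqref{eq:Bf} forms a KMS pair with $f^\beta(t)=f(t+i\beta)$, and
\[
\int|f|\varpi_k\le C,\qquad\int|f^\beta|\varpi_k\le Ce^{-\beta gn/2}.
\]
So (b), with $A=B^*$, gives $|\int f(t)\nu'(B^*\alpha_t^{(k)}(B))\,dt|\le Ce^{-cn}+\delta$. We multiply \eqref{eq:Bf} by $B^*$ and use the Cauchy-Schwarz inequality and \eqref{eq:stat}. The times $|t|>\tau$ contribute negligibly, since $\|B'\|\le\poly$. We obtain
\[
\nu'(|B|^2)\le Cn^{-1}\nu'(|B|^2)^{1/2}\nu'(|B'|^2)^{1/2}+Ce^{-cn}+\delta .
\]
On the range of $\Pi^\tau_{\{x\}[1]}$ the cutoff does not affect $B'$, and the complementary projection has negligible expectation. Hence \eqref{eq:B'} yields \eqref{eq:key}. Since $m_y\le\tau_k$, we conclude from \eqref{eq:tail} that
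\begin{equation}\label{eq:newtail}
\nu'\big(\one(n_x>\tau_{k-1})\big)\le C\tau_k\exp(-\tau_{k-1}^{1/2})\qquad\text{for }x\in Q'[3L_{k-1}].
\end{equation}
This implies (a) at scale $k-1$.

\medskip\noindent\textbf{Step 3.} Let $A$ and $B$ be as in (b) at scale $k-1$, for the region $Q'$. Then $B$ is also $k$-tame. By Step 1 and $\varpi_k\le\varpi_{k-1}$, the inequality in (b) holds for the dynamics $\alpha^{(k)}$, with weight $\varpi_{k-1}$ and constant $C\eta_k^{1/2}$.

Now replace $\alpha^{(k)}$ by $\alpha^{(k-1)}$. For $|t|\le2\tau_{k-1}$ we use \eqref{eq:newtail} and Lemma \ref{lem:tame}, applied to $B$ and $B^*$. For larger $|t|$ we use the trivial bound $2$. In both cases, each of the two expectations changes by at most $\exp(-\tau_{k-1}^{1/2}/3)\,\varpi_{k-1}(t)$. The total constant is less than $\eta_{k-1}$, and \eqref{eq:closed} is proven.
\end{proof}

\begin{proof}[Proof of \textup{(E0)}]
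Since $\Lambda$ is finite and $g>0$, we have $\omega(e^N)<\infty$. Let $k$ be large, depending on $\Lambda$. Then $\omega(\one(N>\tau_k))\le e^{-\tau_k/2}$. Moreover, for every $k$-tame $B$, the operators $\alpha_t^{(k)}(B)$ and $B_t$ agree on $\{N\le\tau_k\}$, because $\tau_k+2\tau_k|\Lambda|\le M_k$. The exact KMS identity then gives $\omega\in\cS_k(Q,\eta_k)$ for all $Q$.

Finally, \eqref{eq:closed} with $T=0$ says that $\cS_k(Q'[\lambda_k],\eta_k)\subset\cS_{k-1}(Q',\eta_{k-1})$. So (E0) follows at all scales by downward induction.
\end{proof}

\end{document}
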